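\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Zeros of the Ruelle zeta function]%
{A trace formula for the zeros of the Ruelle zeta function for surfaces}
\author{Claude}
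\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Selberg trace formula, with a remainder which decays at high
frequency, for the zeros of the Ruelle zeta function of an arbitrary
negatively curved oriented surface. As a consequence, the unmarked length
spectrum determines the area, the Liouville entropy and, if it is simple, the
Lyapunov exponent of every closed geodesic.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $\Sigma$ be a closed connected oriented $C^\infty$ Riemannian surface whose
curvature is at most $-\nu^2$ for some $\nu>0$, and let $\cG$ be the set of its
oriented primitive closed geodesics. Each $\gamma\in\cG$ has a length
$\ell_\gamma$ and a \emph{multiplier} $\Lambda_\gamma>1$, the expanding eigenvalue
of its linearized Poincar\'e map. The \emph{length spectrum} is the list of the
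numbers $\ell_\gamma$, with multiplicities but with no marking by homotopy
classes. It carries the same information as the first of the functions
$$
\zeta_R(s):=\prod_{\gamma\in\cG}(1-e^{-s\ell_\gamma}),\qquad
Z(s):=\prod_{\gamma\in\cG}\prod_{j=0}^\infty(1-\Lambda_\gamma^{-j}e^{-s\ell_\gamma}),
\qquad \Re s\gg1.
$$
In curvature $-1$ we have $\Lambda_\gamma=e^{\ell_\gamma}$ and $Z$ is the Selberg
zeta function. In variable curvature there is no visible relation between
multipliers and lengths.

The Ruelle zeta function $\zeta_R$ is meromorphic in $\mathbb C$ \cite{GLP,DZ16},
and Dyatlov and Zworski \cite{DZ17} recovered the genus of $\Sigma$ from its zero
at the origin. We show that the zeros far from the origin see the geometry.

\begin{theo}\label{t:inverse}
The length spectrum of $\Sigma$ determines
\begin{enumerate}
\item the area of $\Sigma$;
\item the entropy $\mathbf h$ of the geodesic flow with respect to the Liouville measure;
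\item the function $Z$, that is, for every $t>0$ the number
\begin{equation}\label{e:weights}
\sum_{\gamma\in\cG,\ k\geq1:\ k\ell_\gamma=t}\ \frac{\ell_\gamma}{1-\Lambda_\gamma^{-k}} .
\end{equation}
\end{enumerate}
If the length spectrum is simple, meaning that each length belongs to just one
geodesic up to orientation, then it determines every $\Lambda_\gamma$.
\end{theo}

The reason is that these zeros obey the Selberg trace formula.

\begin{theo}\label{t:trace}
Fix $0<\sigma<\nu/2$ and let $s_j$ be the zeros of $\zeta_R$ in $\Re s>\sigma$,
repeated according to multiplicity. For $\varphi\in C_c^\infty(\RR)$ and
$R\to+\infty$,
\begin{equation}\label{e:trace}
\sum_j\int_\RR\varphi(t)e^{(s_j+iR)t}\,dt
=\Area(\Sigma)R\,\varphi(0)
+\sum_{\gamma\in\cG}\sum_{k\in\mathbb Z\setminus0}
\frac{\ell_\gamma\,e^{iRk\ell_\gamma}\varphi(k\ell_\gamma)}{|1-\Lambda_\gamma^{-k}|}
+E(R).
\end{equation}
If $0\notin\supp\varphi$ then $E(R)=\cO(R^{-\delta})$, where $\delta>0$ depends
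only on $\Sigma$. In general $E(R)=\cO(R^\varepsilon)$ for every $\varepsilon>0$.
\end{theo}

The formula can also be read in the opposite direction.

\begin{theo}\label{t:one}
Let $\Sigma_1,\Sigma_2$ be two surfaces as above and let $0<\sigma<\nu/2$. If their
Ruelle zeta functions have the same zeros in $\Re s>\sigma$, with multiplicities
and up to finitely many exceptions, then their length spectra are equal. In
particular, let $d(\ell)$ be the difference of the multiplicities of $\ell$ in the
two length spectra. If $\sum_\ell|d(\ell)|e^{-\sigma\ell}<\infty$, then $d=0$.
\end{theo}

\noindent\textbf{Remarks.}
1. In curvature $-1$ the $s_j$ are, with finitely many exceptions, the numbers
$\frac12\pm ir_j$, where $\frac14+r_j^2$ are the eigenvalues of the Laplacian.
Then \eqref{e:trace} is Selberg's formula \cite{Selberg}.

\noindent
2. The logarithmic derivative of $\zeta_R$ involves all of its zeros and poles,
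and it gives a closed geodesic the weight $\ell_\gamma$. According to
\eqref{e:trace}, the zeros in the right half-plane, taken alone, give it the weight
$\ell_\gamma/(1-\Lambda_\gamma^{-k})$. This is how a function built from lengths
reveals multipliers.

\noindent
3. We also obtain, for every $\varepsilon>0$,
\begin{gather}
\label{e:weyl}
\#\{j\colon 0\leq\Im s_j\leq R\}=\frac{\Area(\Sigma)}{4\pi}R^2+\cO(R^{1+\varepsilon}),\\
\label{e:line}
\#\{j\colon|\Im s_j-R|\leq1,\ |\Re s_j-\mathbf h/2|>\varepsilon\}=o(R).
\end{gather}

\noindent
4. By Theorem~\ref{t:inverse} and \cite{DG}, a simple length spectrum determines
the leading singularity of the wave trace at every closed geodesic. The length
spectrum does not determine the metric \cite{Vigneras}. When it is not simple, we
claim only the sums \eqref{e:weights} and not the individual multipliers.

\medskip

For hyperbolic surfaces the equivalence of lengths and eigenvalues goes back to
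Selberg \cite{Selberg} and Huber \cite{Huber}. Statements like the last part of
Theorem~\ref{t:one} were proved in constant curvature by Bhagwat--Rajan \cite{BhR}
and Kelmer \cite{Kelmer}. In variable curvature the \emph{marked} length spectrum
determines the metric \cite{Otal,Croke}. A marking also gives direct access to
multipliers, through orbits which shadow a homoclinic one; see \cite{BDKL} for
billiards. Much less is known without a marking. DeWitt--Durham--Marshall
Reber--O'Hare \cite{DDMO} proved local rigidity at metrics with exponentially
separated lengths. Humbert \cite{Humbert} used the density of the poles of
$\zeta_R$ to compare strictly $\frac19$-pinched metrics with hyperbolic ones. Our
results need no pinching, closeness or separation hypothesis.

The high frequency spectrum of contact Anosov flows was described by Faure and
Tsujii \cite{FT17,FT24}. They found that it lies in vertical bands, and proved a
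Weyl law and a concentration property for isolated bands. The gap in
Lemma~\ref{l:resonances}, the leading term in \eqref{e:weyl}, and \eqref{e:line}
are instances of these phenomena, and parts (1) and (2) of
Theorem~\ref{t:inverse} can presumably also be derived from their work. The main
new point is the precision of \eqref{e:trace}, on which part (3) and
Theorem~\ref{t:one} depend: about $R$ terms of size one are summed with an error
tending to zero, at fixed times of either sign. The local trace formula of
Jin--Zworski \cite{JZ}, and the Gutzwiller formula for prequantum maps in
\cite{FT15}, have remainders which are small for large positive times but grow
with the frequency.

The proof takes place on the space $\cN\simeq S^1\times\RR$ of horocycles in the
universal cover, where the geodesic flow is a translation. In
\S\ref{s:resonances} we realize the $s_j$ as the spectrum of this translation on a
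Hilbert space $\cK$ of distributions on $\cN$ invariant under the fundamental
group. The link between resonances and horocycle invariant distributions comes
from Flaminio--Forni \cite{FF} and Faure--Guillarmou \cite{FG}.

We then follow Selberg and compute the trace by a sum over the group, using a
partition of unity in $T^*\cN$. By a theorem of Hurder and Katok \cite{HK}, the
group acts by maps of class $C^{1+\beta}$ for every $\beta<1$. This is where
dimension two is essential. The resulting semiclassical calculus, with $h=1/R$,
has errors $h^\beta$. That is not quite enough, since there are $h^{-1}$
eigenvalues to sum. The missing power of $h$ is gained in
Lemma~\ref{l:reproduce}, by correcting a short Poincar\'e series with a second one
whose length grows as $h\to0$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Ingredients}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
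\subsection{Geodesic flows and horocycles}

Let $M=S\Sigma$, let $X$ generate the geodesic flow, and let $\alpha$ be the
contact form. We integrate on $M$ with respect to $|\alpha\wedge d\alpha|$, so
that $\vol(M)=2\pi\Area(\Sigma)$. Write $E_u,E_s$ for the unstable and stable
bundles. By \cite{HK} the bundle $\RR X\oplus E_u$ is of class $C^{1+\beta}$ for
every $\beta<1$. Hence so is $E_u$, its intersection with $\ker\alpha$. Let $U$
be a unit vector field spanning $E_u$, and define $J_t\in C^1(M)$ by
$de^{tX}(v)U(v)=J_t(v)U(e^{tX}v)$. Then
\begin{equation}\label{e:J}
C^{-1}e^{\nu t}\leq J_t\leq Ce^{Ct},\qquad t\geq0 .
\end{equation}

The number $\beta\in[\frac34,1)$ will be chosen last. The letter $C$ denotes
varying constants. Those which appear in an exponent or multiply a logarithm do
not depend on $\beta$ or on the test functions.

Let $\Sigma=\Gamma\backslash\widetilde\Sigma$ and $\widetilde M=S\widetilde\Sigma$.
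Fix $o\in\widetilde\Sigma$ and put $|g|:=d(o,go)$ for $g\in\Gamma$. Let $v_p$,
$p\in S^1=\RR/2\pi\mathbb Z$, be the unit vectors at $o$. We identify $p$ with the
backward endpoint of $v_p$ in $\partial\widetilde\Sigma$. Every orbit of $U$ in
$\widetilde M$ contains exactly one vector $e^{rX}v_p$, so the space of these
orbits is the cylinder
$$
\cN:=S^1\times\RR\ni z=(p,r).
$$
The circle $\{v_p\}$ is transversal to $\RR X\oplus E_u$. Thus
$(p,r,x)\mapsto e^{xU}e^{rX}v_p$ is a $C^{1+\beta}$ diffeomorphism
$\cN\times\RR\to\widetilde M$. The flow and the group induce commuting actions on
$\cN$,
$$
e^{tX}(p,r)=(p,r+t),\qquad g(p,r)=(gp,r+r_g(p)).
$$
Here $r_g$ is the Busemann cocycle, so $|r_g|\leq|g|$. We write $g'>0$ for the
derivative of $p\mapsto gp$.

In these coordinates $\alpha=dr+\eta\,dp$, where $\eta=0$ for $x=0$. The function
$m:=\partial_x\eta=d\alpha(U,\partial_p)$ does not vanish, and we choose the sign
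of $U$ so that $m>0$. It is comparable to the length of the $E_s$ component of
$\partial_p$. The volume is $m\,dp\,dr\,dx$, so
$\partial_x\log m=\operatorname{div}U$ is bounded. Invariance of $d\alpha$ gives
\begin{equation}\label{e:m}
m\circ e^{tX}=m/J_t,\qquad m\circ g=m/g'.
\end{equation}
We write covectors on $\cN$ as $\xi=\eta\,dp+\tau\,dr$ and lift both actions to
$T^*\cN$. They preserve $\tau$.

\begin{lemm}\label{l:phase}
The map $(z,x)\mapsto(z,dr+\eta(z,x)\,dp)$ is a homeomorphism of $\widetilde M$ onto
$\{\tau=1\}\subset T^*\cN$. It commutes with $\Gamma$ and $e^{tX}$, and takes the
volume to $dp\,dr\,d\eta$. The base point of the vector $(p,r,\eta)$ lies within
distance $C(|r|+\log(2+|\eta|))$ of $o$.
\end{lemm}

\begin{proof}
The map is equivariant because $\alpha$ is invariant, and injective because
$m>0$. Given $v=(p,r,x)$, let $T\geq\max(r,0)$ be the first time at which
$e^{-TX}v$ and $e^{(r-T)X}v_p$ are at distance at most $1$ along their $U$-orbit.
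The base point of $v$ is within $2T+|r|+1$ of $o$. If $T>\max(r,0)$ then the
distance along the orbit equals $1$. As $\eta$ is flow invariant, \eqref{e:J} and
\eqref{e:m} then give
$$
|\eta(v)|\geq C^{-1}m(e^{(r-T)X}v_p)\geq C^{-1}e^{\nu(T-r)} .
$$
This proves the last claim. It also shows that $|\eta|\to\infty$ as
$|x|\to\infty$, so the map is onto.
\end{proof}

From now on we identify $\widetilde M$ with $\{\tau=1\}$. The action of $\Gamma$ is
linear in the fibers, so it is proper and cocompact on
$\{\frac12\leq\tau\leq\frac32\}$. Note that $g^{-1}\{\eta=0\}=\{\eta=r_g'(p)\}$.

Let $\tilde\gamma\subset\widetilde M$ be a lift of $\gamma\in\cG$, with backward
endpoint $p_0$, and let $k\in\mathbb Z\setminus0$. There is a unique $g\in\Gamma$
such that $ge^{k\ell_\gamma X}$ is the identity on $\tilde\gamma$. By \eqref{e:m},
\begin{equation}\label{e:fixed}
gp_0=p_0,\qquad r_g(p_0)=-k\ell_\gamma,\qquad g'(p_0)=\Lambda_\gamma^{-k}.
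\end{equation}
This gives a bijection between pairs $(\tilde\gamma,k)$ and pairs $(g,p_0)$, where
$g\neq1$ and $p_0$ belongs to the two point set $\Fix g\subset S^1$.

\begin{lemm}\label{l:group}
There are at most $Ce^{CL}$ elements with $|g|\leq L$. The $C^{1+\beta}$ norms of
$p\mapsto gp$ and of $r_g$ are at most $Ce^{C|g|}$. For $g\neq1$,
\begin{equation}\label{e:move}
|p-gp|\geq C^{-1}e^{-C|g|}\dist(p,\Fix g).
\end{equation}
\end{lemm}

\begin{proof}
Write $g$ as a word of length at most $C|g|+C$ in a finite generating set. This
gives the first claim, and the second follows by the chain rule. The exponent
depends only on the $C^1$ norms of the generators.

Put $\epsilon=\dist(p,\Fix g)$. By \eqref{e:fixed}, $|g'-1|$ is bounded below on
$\Fix g$, uniformly in $g$. So \eqref{e:move} follows from Taylor's formula if
$\epsilon\leq C^{-1}e^{-C|g|}$. Otherwise, let $y$ be the projection of the boundary
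point $p$ to the axis of $g$. Recall that the endpoints of a geodesic at distance
$D$ from $o$ subtend at $o$ an angle between $C^{-1}e^{-CD}$ and $Ce^{-\nu D}$.
All three sides of the ideal triangle with vertices $p$ and $\Fix g$ therefore pass
within $C+C|g|$ of $o$, and so $d(o,y)\leq C+C|g|$. The projections $y,gy$ of
$p,gp$ are at least the systole of $\Sigma$ apart. Hence the geodesic from $p$ to
$gp$ passes at a bounded distance from $y$, and $|p-gp|\geq C^{-1}e^{-C|g|}$.
\end{proof}

Distributions on $\cN$ are treated as densities. Thus the two actions are
$$
g_*v:=(v/g')\circ g^{-1},\qquad V_tv(p,r):=v(p,r-t).
$$
Both preserve $H^{-1}_{\rm loc}(\cN)$, since $C^1$ diffeomorphisms preserve
$H^1_{\rm comp}(\cN)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Microlocal analysis}

For smooth symbols we use the standard semiclassical calculus \cite{Zw}. We also
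need a version which survives $C^{1+\beta}$ changes of variables. Besides
$0<h<1$ it has a parameter $\rho\geq1$, which will be either $1$ or a small power
of $1/h$.

By a \emph{symbol} we mean a function $c(z,\xi)$ on $T^*\cN$, possibly depending on
$\rho$, which is supported in $\{|r|\leq C+C\log\rho,\ |\xi|\leq C\rho^C\}$ and
satisfies
$$
\sup_\xi\|\partial_\xi^jc(\cdot,\xi)\|_{C^\beta}\leq C_j\rho^{C(1+|j|)}
\quad\text{for all multiindices }j .
$$
Fix a smooth cutoff $\chi_0$, supported in the unit disc and equal to $1$ near $0$.
Let $\Op(c)$ be the operator with kernel
$$
h^{-2}\check c\Big(z,\frac{z-z'}h\Big)\chi_0(z-z'),\qquad
\check c(z,y):=\frac1{(2\pi)^2}\int_{\RR^2}e^{iy\cdot\xi}c(z,\xi)\,d\xi .
$$
A \emph{remainder} is an operator whose kernel $Y(z,z')$ is continuous, is supported
in $\{|r|,|r'|\leq C+C\log\rho\}$, and satisfies for all $N$
\begin{equation}\label{e:remainder}
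|Y|+h|\nabla_{z'}Y|\leq C_Nh^{\beta-2}\rho^C
\big\langle|z-z'|/(h\rho^C)\big\rangle^{-N}.
\end{equation}
We say that an operator \emph{has symbol} $c$ if it differs from $\Op(c)$ by a
remainder. The norm of $H_h^{-1}$ is $\|\langle hD\rangle^{-1}v\|_{L^2}$, which is
at most $h^{-1}\|v\|_{H^{-1}}$.

\begin{lemm}\label{l:calculus}
Suppose that $Y_1,Y_2$ have symbols $c_1,c_2$, and that $|g|\leq C+C\log\rho$. Then
$Y_1Y_2$ has symbol $c_1c_2$, and $g_*Y_1g_*^{-1}$ has symbol $c_1\circ g^{-1}$.
Remainders are $\cO(h^\beta\rho^C)$ as operators $H_h^{-1}\to L^2$. On $L^2$ we have
$\Op(c)=\cO(\rho^C)$ and $\Op(c)^*=\Op(\bar c)+\cO(h^\beta\rho^C)$.
\end{lemm}

\begin{proof}
The function $\check c(z,y)$ and its first two derivatives in $y$ are
$\cO(\rho^C\langle y/\rho^C\rangle^{-N})$ in $C^\beta_z$. An additional factor
$|z-z'|^\beta$ therefore turns the kernel of $\Op(c)$ into one of the size allowed
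in \eqref{e:remainder}. In particular the cutoffs $\chi_0$ can be disregarded.

In the kernel of $\Op(c_1)\Op(c_2)$, replace $\check c_2(z'',(z''-z')/h)$ by
$\check c_2(z,(z''-z')/h)$. The error contains the factor $|z-z''|^\beta$. What is
left is a convolution, equal to the kernel of $\Op(c_1c_2)$. The adjoint is treated
in the same way.

If $Y$ has kernel $Y(z,z')$, then the kernel of $g_*Yg_*^{-1}$ at $(gz,gz')$ is
$Y(z,z')/\det dg(z)$. By Lemma~\ref{l:group}, $g$ is bi-Lipschitz with constant
$C\rho^C$, and near the diagonal
$$
z-z'=dg(z)^{-1}(gz-gz')+\cO(\rho^C|z-z'|^{1+\beta}),\quad
dg(z')^{-1}=dg(z)^{-1}+\cO(\rho^C|z-z'|^\beta).
$$
Dropping these errors in the kernel and in its gradient gives the kernel of
$\Op(c_1\circ g^{-1})$, modulo a remainder. Products and conjugates involving
remainders are estimated directly from \eqref{e:remainder}. The operator bounds
follow from Schur's test, after writing elements of $H_h^{-1}$ as
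$v_0+h\operatorname{div}v_1$ with $v_0,v_1\in L^2$.
\end{proof}

\begin{lemm}\label{l:defect}
Let $h=h_n\to0$ and let $v_n$ be bounded in $H^{-1}_{h,\rm loc}(\cN)$. Assume that
$(hD_r-1)v_n\to0$ and $g_*v_n-v_n\to0$ in this space, for every $g\in\Gamma$. Then
there is a finite measure $\mu$ on $M$ such that, along a subsequence,
$$
\|\Op(c)v_n\|_{L^2}^2\to\int_{\widetilde M}|c|^2\,m\,d\mu
\quad\text{for every fixed symbol }c.
$$
\end{lemm}

\begin{proof}
Let $\mu_1$ be a defect measure of $v_n$, see \cite[Chapter 5]{Zw}. It lives on
$\{\tau=1\}$. We have $\|\Op(c)v_n\|^2\to\int|c|^2d\mu_1$ for smooth $c$, and so for
all fixed symbols by mollification in $z$. Since
$\Op(c)g_*=g_*\Op(c\circ g)+\cO(h^\beta)$ and $\|g_*f\|^2=\int|f|^2/g'$, we get
$\int|c|^2d\mu_1=\int|c\circ g|^2(g')^{-1}d\mu_1$. By \eqref{e:m} the measure
$\mu:=\mu_1/m$ is $\Gamma$-invariant.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
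\subsection{Pollicott--Ruelle resonances}\label{s:resonances}

For $u\in C^1(M)$ put $V_tu:=(J_tu)\circ e^{-tX}$. This is the action of the flow on
the vector field $uU$, or equivalently on the 1-form $u\,\iota_Ud\alpha$. We
associate to $u$ a function on $\cN$ and a function on $M$:
$$
u_0:=(mu)|_{\eta=0},\qquad w:=\operatorname{div}(uU)=\partial_\eta(mu).
$$
The pair associated to $V_tu$ is $(V_tu_0,\,w\circ e^{-tX})$. Since $u$ is
$\Gamma$-invariant, \eqref{e:m} gives
\begin{equation}\label{e:cocycle}
(g_*u_0-u_0)(p,r)=\int_0^{r'_{g^{-1}}(p)}w(p,r,\eta)\,d\eta .
\end{equation}
Fix $\chi=\chi(r)\in C_c^\infty(\RR)$ equal to $1$ for
$|r|\leq\operatorname{diam}\Sigma+1$. Let $\cH$ be the completion of $C^1(M)$ in the
Hilbert norm
$$
\|u\|^2:=\|\chi u_0\|^2_{H^{-1}(\cN)}+\|(1+X)^{-1}w\|_{L^2(M)}^2 .
$$
The upper limit in \eqref{e:cocycle} does not depend on $r$, and $X=\partial_r$ in
the coordinates $(p,r,\eta)$. Hence
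\begin{equation}\label{e:almost}
|\langle g_*u_0-u_0,f\rangle|\leq C\|f\|_{H^1}\|(1+X)^{-1}w\|_{L^2},
\end{equation}
where $C$ depends only on bounds for $r$ and $r'_{g^{-1}}$ on $\supp f$. The
translates of the interior of $\{\chi=1\}$ under $\Gamma$ cover $\cN$, so $\|u\|$
controls $u_0$ in $H^{-1}_{\rm loc}(\cN)$. It follows that $V_t$ is a strongly
continuous group on $\cH$. We denote its generator by $A$.

The formula $mu=u_0+\int_0^\eta w$ shows in the same way that $\cH$ maps
continuously to the dual of $C^1(M)$. This map is injective, because the image of
$u$ determines $w$ and then $u_0$. If $u,w\in L^2(M)$, then $u\in\cH$ by Friedrichs'
lemma, and the local $L^2$ norms of $u_0$ are bounded by
$C(\|u\|_{L^2}+\|w\|_{L^2})$.

The next lemma is an inequality of Lasota--Yorke type. For a compactly supported
distribution on $\cN$ we use Fourier series on a large torus
$S^1\times\RR/L\mathbb Z$. We let $Q_\rho$ be the projection onto the frequencies
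$|\eta|>\rho\langle\tau\rangle$.

\begin{lemm}\label{l:LY}
There is $C_1>0$ such that for each $\chi_1=\chi_1(r)\in C_c^\infty(\RR)$,
$$
\|Q_\rho\chi_1V_Tu_0\|_{H^{-1}}\leq C\|u\|,\qquad u\in\cH,\quad T\geq0,\quad
\rho\geq e^{C_1T}.
$$
\end{lemm}

\begin{proof}
By duality it suffices to prove, for $f$ supported in a fixed compact set, that
\begin{equation}\label{e:LY}
|\langle V_Tu_0,f\rangle|\leq C\big(\|\partial_pf\|_{L^2}
+e^{C_1T}(\|\partial_rf\|_{L^2}+\|f\|_{L^2})\big)\|u\|.
\end{equation}
The speed of the curve $p\mapsto e^{-TX}v_p$ is comparable to $m$. Cover this curve
by arcs of length comparable to $1$ with bounded overlap, corresponding to
intervals $I_i\subset S^1$. Each arc contracts exponentially under $e^{tX}$ for
$0\leq t\leq T$. By \eqref{e:m} and the usual distortion estimate for $J_T$, the
function $m$ is comparable on the $i$th arc to $m_i:=|I_i|^{-1}\leq Ce^{CT}$. Take a
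partition of unity $\omega_i(p)$ subordinate to the $I_i$, with
$|\omega_i'|\leq Cm_i$.

Choose $g_i\in\Gamma$ which moves the $i$th arc into a fixed compact subset of
$\widetilde M$. Then $g_i'$ is comparable to $m_i$ on $I_i$, by \eqref{e:m}. The
functions $r_{g_i}-T$ on $I_i$ and $r'_{g_i^{-1}}$ on $g_iI_i$ are uniformly bounded,
since they are the $r$ and $\eta$ coordinates of the moved arc. Thus
$f_i:=(\omega_if)\circ e^{TX}\circ g_i^{-1}$ is supported in a fixed compact set, and
$$
\|f_i\|_{H^1}\leq Cm_i^{-1/2}\|\partial_pf\|_{L^2(I_i\times\RR)}
+Cm_i^{1/2}\big(\|\partial_rf\|_{L^2(I_i\times\RR)}+\|f\|_{L^2(I_i\times\RR)}\big).
$$
We have $\langle V_Tu_0,f\rangle=\sum_i\langle g_{i*}u_0,f_i\rangle$, and by
\eqref{e:almost} the $i$th term is at most $C\|f_i\|_{H^1}\|u\|$. Since
$\sum m_i^{-1}\leq C$ and $\sum m_i\leq Ce^{CT}$, the Cauchy--Schwarz inequality
gives \eqref{e:LY}.
\end{proof}

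The complementary frequencies are handled as follows. Fix $\rho$, and let
$b\in C_c^\infty(T^*\cN)$ be equal to $1$ near
$\{r\in\supp\chi,\ |\tau-1|\leq\frac14,\ |\eta|\leq2\rho\}$. The operator $A+i/h$
acts on $u_0$ as $-i(D_r-1/h)$. Splitting the Fourier series at
$|h\tau-1|=\frac14$, we get for all $N$
\begin{equation}\label{e:low}
\|(1-Q_\rho)\chi u_0\|_{H^{-1}}\leq Ch\|\Op(b)u_0\|_{L^2}
+C_Nh^N\big(\|u\|+\|(A+i/h)^Nu\|\big).
\end{equation}

\begin{lemm}\label{l:resonances}
The spectrum of $A$ in $\Re s>0$ is discrete and coincides, with algebraic
multiplicities, with the zeros of $\zeta_R$. If $I\subset(0,\nu/2)$ is compact, then
$(s-A)^{-1}$ exists and is uniformly bounded for $\Re s\in I$ and $|\Im s|$ large.
\end{lemm}

\begin{proof}
Let $\Re s\geq\sigma>0$ and write
$$
u=e^{-sT}V_Tu+\int_0^Te^{-st}V_t(s-A)u\,dt .
$$
The flow preserves $\|(1+X)^{-1}w\|_{L^2}$. Taking $T$ large and using
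Lemma~\ref{l:LY}, we find $\rho$ such that
\begin{equation}\label{e:fredholm}
\|u\|\leq C\|(s-A)u\|+C\|(1-Q_\rho)\chi u_0\|_{H^{-1}} .
\end{equation}
If $u$ and $Au$ are bounded in $\cH$, then $(1-Q_\rho)\chi u_0$ is bounded in $L^2$
of the torus. So the last term is compact on the domain of $A$, and $s-A$ is
semi-Fredholm for $\Re s>0$. It is invertible for large $\Re s$. Hence its inverse
is meromorphic in $\Re s>0$, with poles of finite rank.

We recall from \cite{DZ16} and \cite[\S3.1]{DZ17} that
$\zeta_R=\zeta_1/(\zeta_0\zeta_2)$ with $\zeta_k$ entire. The order of vanishing of
$\zeta_k$ at a point is the rank of the residue there of the meromorphic
continuation of $\int_0^\infty e^{-st}(e^{-tX})^*dt$, acting on smooth $k$-forms
annihilated by $\iota_X$. For $k=0,2$ this integral converges when $\Re s>0$. For
$k=1$ write a smooth form as $u\,\iota_Ud\alpha+u'$, where $u\in C^1(M)$ and $u'$
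vanishes on $\RR X\oplus E_s$. The integral applied to $u'$ converges for $\Re s>0$.
On the first summand it is given by $(s-A)^{-1}u$. The functions $u$ which occur
are dense in $C^1(M)$, hence in $\cH$. So the rank of the residue is the rank of the
spectral projector of $A$.

Suppose that the resolvent bound fails. After complex conjugation if necessary,
there are $\lambda_n=\sigma_n-i/h_n$ and $u_n$ with
$$
h_n\to0,\qquad\sigma_n\to\sigma\in I,\qquad\|u_n\|=1,\qquad(\lambda_n-A)u_n\to0 .
$$
Since $X$ is skew-adjoint, $(1+X)^{-1}w_n\to0$ in $L^2$. By \eqref{e:almost},
Lemma~\ref{l:defect} applies to $v_n=h_n(u_n)_0$. The resulting measure $\mu$ is not
zero, by \eqref{e:fredholm} and \eqref{e:low} with $N=1$. From
$V_tv_n=e^{\lambda_nt}v_n+o(1)$ and \eqref{e:m} we get
$(e^{tX})_*(J_t\mu)=e^{2\sigma t}\mu$. Therefore
$\int_MJ_t\,d\mu=e^{2\sigma t}\mu(M)$. As $2\sigma<\nu$, this contradicts \eqref{e:J}
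for large $t$.
\end{proof}

In particular, changing $\sigma\in(0,\nu/2)$ affects finitely many $s_j$, each of
which contributes $\cO(R^{-\infty})$ to \eqref{e:trace}. We may thus assume that
$\sigma$ is as small as we like, and that no eigenvalue lies on the line
$\Re s=\sigma$. The resolvent is then bounded on that line. By the
Gearhart--Pr\"uss theorem \cite{Pruss}, $V_1$ has no spectrum on the circle of
radius $e^\sigma$. Let $P$ be its spectral projector for the exterior of this
circle, and put $\cK:=P\cH$. Then
\begin{equation}\label{e:dichotomy}
\|V_{-t}P\|\leq Ce^{-\sigma t},\qquad\|V_t(1-P)\|\leq Ce^{\sigma t},\qquad t\geq0,
\end{equation}
and the eigenvalues of $A$ on $\cK$ are the $s_j$.

For $u\in\cK$ we have $V_{-t}u\to0$, which forces $w=0$. Thus $u_0$ is
$\Gamma$-invariant and determines $u$, and \emph{we identify $u\in\cK$ with $u_0$}.
Applying Lemma~\ref{l:LY} to $V_{-T}u$, we get
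\begin{equation}\label{e:tail}
\|Q_\rho\chi_1u\|_{H^{-1}}\leq C\rho^{-\delta_0}\|u\|,\qquad
u\in\cK,\quad\rho\geq1,\quad\delta_0:=\sigma/C_1 .
\end{equation}
In particular there is $\rho_0$ such that
\begin{equation}\label{e:norm}
\|u\|\leq C\|(1-Q_{\rho_0})\chi u\|_{H^{-1}},\qquad u\in\cK .
\end{equation}

\begin{lemm}\label{l:traceclass}
Let $s=C_0-iR$, with $C_0$ large and fixed and $R\geq1$. Then $(A-s)^{-3}$ is of trace
class on $\cK$, with trace norm $\cO(R)$.
\end{lemm}

\begin{proof}
Let $k\geq1$. Require the Fourier coefficients of $\chi u$ with $|\tau-R|\leq k$ and
$|\eta|\leq\rho_0\langle\tau\rangle$ to vanish. These are at most $Ck(R+k)$
conditions. Under them \eqref{e:norm} gives
$$
\|u\|\leq Ck^{-3}\|(D_r-R)^3\chi u\|_{H^{-1}}\leq Ck^{-3}\|(A-s)^3u\|.
$$
So the singular values of $(A-s)^{-3}$ with index above $Ck(R+k)$ are at most
$Ck^{-3}$. Their sum is $\cO(R)$.
\end{proof}

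By Weyl's inequality it follows that
\begin{equation}\label{e:local}
\#\{j\colon|\Im s_j+R|\leq1\}=\cO(R).
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof}

In this section $h=1/R$. We give $\cH$ and $\cK$ the rescaled norm
$\|u\|_h:=h^{-1}\|u\|$, which controls $u_0$ in $H^{-1}_{h,\rm loc}(\cN)$. Trace
norms are denoted by $\|\cdot\|_{\tr}$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Zeros and Poincar\'e series}

Fix $T_0$ with $\supp\varphi\subset(-T_0,T_0)$. For $\psi\in C_c^\infty((-T_0,T_0))$
put
$$
\Psi_\psi:=\int_\RR\psi(t)e^{it/h}V_t\,dt .
$$
On $\cN$ this is the Fourier multiplier $\hat\psi(D_r-1/h)$. We have
$(A+i/h)\Psi_\psi=-\Psi_{\psi'}$, so Lemma~\ref{l:traceclass} gives
\begin{equation}\label{e:Psi}
\|\Psi_\psi|_\cK\|_{\tr}=\cO(h^{-1}).
\end{equation}
The generalized eigenspaces of $\Psi_\varphi|_\cK$ for nonzero eigenvalues are finite
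dimensional and $V_t$-invariant, so they are sums of generalized eigenspaces of
$A$. By Lidskii's theorem, the left side of \eqref{e:trace} equals
$\tr_\cK\Psi_\varphi$.

We now build an explicit model for this operator. Choose a fixed symbol $a\geq0$,
supported in $\{|\tau-1|\leq\frac12\}$, such that
\begin{equation}\label{e:partition}
\sum_{g\in\Gamma}a\circ g=1\quad\text{for }|\tau-1|\leq\tfrac14 .
\end{equation}
To obtain it, take a function $a_0\geq0$ in $C_c^\infty(T^*\cN)$ which is positive on
a large compact set, and multiply $a_0/\sum_ga_0\circ g$ by a cutoff in $\tau$. Next
take $b\in C_c^\infty(T^*\cN)$ as in \eqref{e:low} with $\rho=\rho_0$, and with $b=1$
near $\supp a$. Put $B:=\Op(b)$. Then $B:\cK\to L^2(\cN)$ is uniformly bounded, and
by \eqref{e:norm} and \eqref{e:low},
\begin{equation}\label{e:B}
\|\Psi_\psi u\|_h\leq C\|B\Psi_\psi u\|_{L^2}+\cO(h^\infty)\|u\|_h,\qquad u\in\cK .
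\end{equation}

Let $\Omega:=\bigcup_{|t|\leq T_0}e^{tX}(\supp b)$. Take
$c\in C_c^\infty(\{|\tau-1|<\frac14\})$ equal to $1$ near $\Omega\cap\{\tau=1\}$.
Since $\Psi_\psi$ localizes to $\tau=1$, the standard calculus gives
\begin{equation}\label{e:c}
B\Psi_\psi=B\Psi_\psi\Op(c)+\cO(h^\infty),
\end{equation}
where the error has a smooth kernel with fixed compact support. Let
$S_0\subset\Gamma$ be the finite set of $g$ for which $g(\supp a)$ meets
$\Omega\cup\supp c$. For a finite set $S_i\subset\Gamma$ write
$$
G_i:=\sum_{g\in S_i}g_*\Op(a),\qquad\Pi_i:=\sum_{g\in S_i}g_*\Op(a)Bg_*^{-1}.
$$
Note that $G_iB=\Pi_i$ on $\Gamma$-invariant distributions. By \eqref{e:partition}
and Lemma~\ref{l:calculus} with $\rho=1$, the operator $\Op(c)(1-\Pi_0)$ is a
remainder. Its kernel is supported in a fixed set $\{|r|,|r'|\leq L\}$, and
\begin{equation}\label{e:first}
\Op(c)(1-\Pi_0)=\cO(h^\beta):H_h^{-1}\to L^2 .
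\end{equation}

The second, longer series depends on $\rho:=h^{-\kappa}$, where $\kappa>0$ is small.
Fix $\theta\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and
$\chi_1\in C_c^\infty(\RR)$ equal to $1$ near $[-L,L]$. Put
$$
\lambda:=\chi_1(r)\,\theta(8(\tau-1))\,\theta(\eta/\rho),\qquad
S_1:=\{g\colon g(\supp a)\cap\supp\lambda\neq\emptyset\}.
$$
By Lemmas~\ref{l:phase} and \ref{l:group}, $|g|\leq C+C\log\rho$ on $S_1$, and $S_1$
has $\cO(\rho^C)$ elements. Hence $\Op(\lambda)(1-\Pi_1)$ is a remainder. Finally,
define operators on $L^2(\cN)$ by
\begin{equation}\label{e:F}
F:=G_0+(1-\Pi_0)\Op(\lambda)G_1,\qquad\Phi_\psi:=B\Psi_\psi F .
\end{equation}

\begin{prop}\label{p:main}
There is $n$ with the following property. For each $\varepsilon>0$ one can choose
$\kappa,\beta$ and $\delta>0$, independently of $T_0$, so that the statements below
hold. Let $\psi_0,\dots,\psi_n\in C_c^\infty((-T_0,T_0))$, and write
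$\Psi_j=\Psi_{\psi_j}$, $\Phi_j=\Phi_{\psi_j}$.
\begin{enumerate}
\item $\tr_\cK(\Psi_0\cdots\Psi_n)=\tr(\Phi_0\cdots\Phi_n)+\cO(h^\delta)$.
\item $\tr(\Phi_0\cdots\Phi_n)$ equals the right side of \eqref{e:trace} for the test
function $\psi_0*\dots*\psi_n$, with $E=\cO(h^{-\varepsilon})$. If
$0\notin\supp\psi_0+\dots+\supp\psi_n$, then $E=\cO(h^{1/2})$.
\end{enumerate}
\end{prop}

This implies Theorem~\ref{t:trace}. Indeed, by the Dixmier--Malliavin theorem
\cite{DM}, applied $n$ times, $\varphi$ is a finite sum of convolutions
$\psi_0*\dots*\psi_n$ of test functions, where $\supp\psi_0\subset\supp\varphi$ and the
other factors are supported in any prescribed neighborhood of $0$. Moreover
$\Psi_{\psi_0*\dots*\psi_n}=\Psi_0\cdots\Psi_n$.

The parameters are chosen in the following order. Lemma~\ref{l:range} below
restricts $\sigma$ and produces $\delta_1>0$, which is independent of small $\kappa$
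and of $\beta$. We fix $n$ with $(n-2)\delta_1\geq2$. We may assume that
$\varepsilon\leq\frac14$. We then take $\kappa$ so small that $\rho^{\delta_0}$, and each
of the finitely many factors $\rho^C$ below, is at most $h^{-\varepsilon/2}$. Lastly,
$$
\delta:=\kappa\delta_0/2,\qquad\beta:=1-\delta .
$$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Comparison of the traces}

We first show that $B$ intertwines $\Psi_\psi$ and $\Phi_\psi$ with an error smaller
than $h$.

\begin{lemm}\label{l:reproduce}
We have $\|\Phi_\psi\|=\cO(1)$ and $\|\Phi_\psi\|_{\tr}=\cO(h^{-1})$. If $u\in\cK$ and
$v=\Psi_{\tilde\psi}u$ for another test function $\tilde\psi$, then
\begin{equation}\label{e:reproduce}
\|(\Phi_\psi B-B\Psi_\psi)v\|_{L^2}\leq Ch^{1+\delta}\|v\|_h+\cO(h^\infty)\|u\|_h .
\end{equation}
\end{lemm}

\begin{proof}
By \eqref{e:first},
\begin{equation}\label{e:FG}
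\Op(c)F=\Op(c)G_0+\cO(h^\beta\rho^C),
\end{equation}
which is uniformly bounded on $L^2$. The operator
$W:=(1+h^2D_p^2)\big(1+r^2+(D_r-1/h)^2\big)^2$ satisfies
$\|W^{-1}\|_{\tr}=\cO(h^{-1})$, and $WB\Psi_\psi$ is uniformly bounded. Together with
\eqref{e:c} this proves the first two claims.

Since $v$ is $\Gamma$-invariant, \eqref{e:F} gives the factorization
\begin{equation}\label{e:key}
v-FBv=(1-\Pi_0)\big(1-\Op(\lambda)\Pi_1\big)v .
\end{equation}
In view of \eqref{e:c} and \eqref{e:first}, we need to estimate in $H_h^{-1}$, near
$\{|r|\leq L\}$,
$$
\big(1-\Op(\lambda)\Pi_1\big)v=(1-\Op(\lambda))v+\Op(\lambda)(1-\Pi_1)v .
$$
The last operator is a remainder, and it only sees $v$ on $\{|r|\leq C+C\log\rho\}$.
As $\|V_t\|\leq Ce^{C|t|}$, the last term is $\cO(h^\beta\rho^C)\|v\|_h$. In the first
term, the frequencies of $v$ with $|h\tau-1|\geq\frac1{16}$ contribute
$\cO(h^\infty)\|u\|_h$. The other frequencies survive only if $|h\eta|\geq\rho/2$. By
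\eqref{e:tail} they contribute $\cO(\rho^{-\delta_0})\|v\|_h$. Thus the coefficient of
$\|v\|_h$ in \eqref{e:reproduce} is at most
$$
Ch^\beta\big(\rho^{-\delta_0}+h^\beta\rho^C\big)\leq Ch^{1+\delta}.\qedhere
$$
\end{proof}

Next we show that the range of $\Phi_\psi$ is close to $B\cK$. Any positive power of
$h$ is enough here.

\begin{lemm}\label{l:range}
If $\sigma$ is small enough, there are $\delta_1>0$ and operators
$\cE:L^2(\cN)\to\cK$, polynomially bounded in $1/h$, such that for every $\psi$,
$$
N_\psi:=\Phi_\psi-B\Psi_\psi\cE=\cO(h^{\delta_1}),\qquad\Psi_\psi\cE=\cO(1).
$$
\end{lemm}

\begin{proof}
We use the calculus with a parameter $\rho_1=h^{-\kappa_1}$. Here $\kappa_1>0$ is
fixed, independently of $\kappa$ and $\beta$, so that the errors $h^\beta\rho_1^C$
below are at most $\rho_1^{-1}$. Let $\|f\|_{L^2}=1$ and $v=\Op(a)f$. Define a
function on $M$ by
$$
u:=\sum_{g\in\Gamma}\big(m^{-1}\theta(\eta/\rho_1)v\big)\circ g^{-1}.
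$$
The associated pair is
$$
u_0=\sum_gg_*\big(\theta(r_g'/\rho_1)v\big),\qquad
w=\sum_g\tilde w\circ g^{-1},\quad\tilde w:=\rho_1^{-1}\theta'(\eta/\rho_1)v .
$$
By Lemma~\ref{l:phase}, only terms with $|g|\leq C+C\log\rho_1$ contribute on a fixed
compact set. Lemma~\ref{l:group} and \eqref{e:m} then give
$\|u\|_{L^2(M)}\leq C\rho_1^{C_2}$, where $C_2$ depends only on $\Sigma$.

For $g\in S_0$ we have $\theta(r_g'/\rho_1)=1$ when $h$ is small. For $g\notin S_0$
the sets $g(\supp a)$ and $\supp c$ are disjoint. By Lemma~\ref{l:calculus},
\begin{equation}\label{e:u0}
\Op(c)u_0=\Op(c)G_0f+\cO(h^\beta\rho_1^C)_{L^2}.
\end{equation}

We claim that $\|w\|_{L^2(M)}\leq C\rho_1^{-1/2}$. Unfolding gives
$\|w\|^2=\sum_g\langle\tilde w,\tilde w\circ g\rangle_{L^2(\widetilde M)}$, where again
$|g|\leq C+C\log\rho_1$. Each term is at most $\|\tilde w\|^2\leq C\rho_1^{-1}$. We use
this bound for the finitely many $g$ such that $g(\supp a)$ meets $\supp a$. For the
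others we integrate in $\eta$ and obtain
$$
\langle\tilde w,\tilde w\circ g\rangle
=\langle k_g\Op(a)f,\ g_*^{-1}\Op(a)f\rangle_{L^2(\cN)},
$$
where $k_g=k_g(p)$ has $C^\beta$ norm $\cO(\rho_1^C)$. The symbols $k_ga$ and
$a\circ g$ have disjoint supports, so this is $\cO(h^\beta\rho_1^C)$ by
Lemma~\ref{l:calculus}. The claim follows.

In particular $u\in\cH$, and we put $\cE f:=Pu$. Define $T$ by
$e^{\nu T}=\rho_1^{C_2+1}$. Then $\|V_{-T}u\|_{L^2}\leq C\rho_1^{-1}$ by \eqref{e:J}.
Since $|\hat\psi(\tau-1/h)|\leq Ch\langle\tau\rangle$, we get
$$
\|\Psi_\psi V_{-T}u\|_h\leq C\big(\|V_{-T}u\|_{L^2}+\|w\|_{L^2}\big)\leq C\rho_1^{-1/2}.
$$
Assume that $\sigma\leq\nu/(4C_2+4)$. Then by \eqref{e:dichotomy},
$$
\|\Psi_\psi(1-P)u\|_h=\|V_T(1-P)\Psi_\psi V_{-T}u\|_h
\leq Ce^{\sigma T}\rho_1^{-1/2}\leq C\rho_1^{-1/4}.
$$
Combining this with \eqref{e:c}, \eqref{e:FG} and \eqref{e:u0}, we obtain the bound on
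$N_\psi$ with $\delta_1=\kappa_1/4$. In particular $B\Psi_\psi\cE=\cO(1)$, and
\eqref{e:B} gives $\Psi_\psi\cE=\cO(1)$.
\end{proof}

\begin{proof}[Proof of part (1) of Proposition~\ref{p:main}]
Write $\equiv$ for equality modulo $\cO(h^{1+\delta})$ in operator norm, and put
$N_j:=N_{\psi_j}$. Define
$$
\cE_n:=\cE,\qquad\cE_k:=\Psi_{k+1}\cE_{k+1}+\cE N_{k+1}\cdots N_n .
$$
By Lemma~\ref{l:range} each $\Psi_k\cE_k$ is uniformly bounded. Downward induction on
$k$, using \eqref{e:reproduce} and $\Phi_k=B\Psi_k\cE+N_k$, gives
$$
\Phi_k\cdots\Phi_n\equiv B\Psi_k\cE_k+N_k\cdots N_n .
$$
Put $\cE':=\Psi_3\cE_3$. By the choice of $n$ and by \eqref{e:reproduce},
$$
\Phi_3\cdots\Phi_n\equiv B\cE',\qquad\Phi_1\cdots\Phi_n\equiv B\Psi_1\Psi_2\cE' .
$$
We use first the trace norm bound on $\Phi_0$, and then
$\Phi_0B\Psi_1\equiv B\Psi_0\Psi_1$ together with \eqref{e:Psi} for $\Psi_2$. Modulo
$\cO(h^\delta)$ this gives
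\begin{equation}\label{e:cyclic}
\tr(\Phi_0\cdots\Phi_n)=\tr(\Phi_0B\Psi_1\Psi_2\cE')
=\tr(B\Psi_0\Psi_1\Psi_2\cE')=\tr_\cK(\Psi_1\Psi_2\cE'B\Psi_0).
\end{equation}
Repeated use of \eqref{e:reproduce} also shows that
$$
B\cE'B\Psi_0\equiv\Phi_3\cdots\Phi_nB\Psi_0\equiv B\Psi_3\cdots\Psi_n\Psi_0 .
$$
Both ends of this chain begin with $B\Psi_3$, so \eqref{e:B} allows us to cancel $B$.
Thus $\cE'B\Psi_0\equiv\Psi_3\cdots\Psi_n\Psi_0$. We insert this in \eqref{e:cyclic}
and use \eqref{e:Psi} once more.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Contributions of closed geodesics}

\begin{proof}[Proof of part (2) of Proposition~\ref{p:main}]
Here we write $\varphi=\psi_0*\dots*\psi_n$. Move all the operators $g_*$ and $V_t$ to
the right. By Lemma~\ref{l:calculus},
$$
\Phi_0\cdots\Phi_n=\int\psi_0(t_0)\cdots\psi_n(t_n)e^{it/h}
\sum_gY_g\,g_*V_t\ dt_0\cdots dt_n,\qquad t:=t_0+\dots+t_n .
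$$
The sum runs over $|g|\leq C+C\log\rho$. Each $Y_g$ has a symbol $c_g$, which
satisfies the same H\"older bounds in the $t_j$ as in $z$. We claim that for all
$g\in\Gamma$, with $c_g:=0$ for the elements which do not occur,
\begin{equation}\label{e:symbol}
c_g=b\cdot a\circ(ge^{tX})^{-1}\quad\text{for }|\tau-1|\leq\tfrac14 .
\end{equation}
For a single factor $BV_tF$ this follows from the choice of $S_0$. Indeed, for these
$\tau$ the symbol of $1-\Pi_0$ vanishes on $\Omega$, so the second term of $F$ does
not contribute. The form \eqref{e:symbol} is preserved under products, because
$ab=a$ and $\sum_{g_1}a\circ(g_1e^{t_1X})^{-1}=1$.

The operator $\Phi_0\cdots\Phi_n$ is of trace class, with a continuous compactly
supported kernel. So its trace is the integral of the kernel over the diagonal. Fix
$t_1,\dots,t_n$, denote their sum by $t'$, and use $t$ as a variable in place of
$t_0$. We have to evaluate
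$$
I_g:=\int_\RR\int_\cN\psi_0(t-t')e^{it/h}\,Y_g(z,ge^{tX}z)\,dz\,dt,\qquad
z-ge^{tX}z=\big(p-gp,\,-t-r_g(p)\big).
$$

Let $g\neq1$. By \eqref{e:move},
$$
\int_\RR\int_{S^1}h^{-2}\Big\langle\frac{|p-gp|+|t+r_g(p)|}{h\rho^C}\Big\rangle^{-3}
dp\,dt=\cO(\rho^C).
$$
Hence the remainder in $Y_g$ contributes $\cO(h^\beta\rho^C)$ to $I_g$. For the same
reason the kernel of $\Op(c_g)$ decays rapidly, on the scale $h\rho^C$, as $p$ moves
away from $\Fix g$. Near $p_0\in\Fix g$ substitute
$$
p=p_0+hy_1,\qquad t=-r_g(p)-hy_2,
$$
and put $t_*:=-r_g(p_0)$. Up to errors $\cO(h^\beta\rho^C|y_1|^{1+\beta})$,
$$
(p-gp)/h=(1-g'(p_0))y_1,\qquad t/h=t_*/h-r_g'(p_0)y_1-y_2 .
$$
We also freeze $\psi_0$ and $c_g$ at $p=p_0$, $t=t_*$. With a total error
$\cO(h^\beta\rho^C)$, the contribution of $p_0$ becomes
\begin{multline*}
\psi_0(t_*-t')e^{it_*/h}\int_\RR\int_{\RR^2}
\check c_g\big(p_0,r;(1-g'(p_0))y_1,y_2\big)e^{-ir_g'(p_0)y_1-iy_2}\,dy\,dr\\
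=\frac{\psi_0(t_*-t')e^{it_*/h}}{|1-g'(p_0)|}\int_\RR c_g(p_0,r;\eta_0,1)\,dr,
\qquad\eta_0:=\frac{r_g'(p_0)}{1-g'(p_0)} .
\end{multline*}
The line $\{(p_0,r,\eta_0)\colon r\in\RR\}\subset\widetilde M$ is fixed pointwise by
$ge^{t_*X}$. It is therefore the orbit $\tilde\gamma$ from \eqref{e:fixed}. Thus
$t_*=k\ell_\gamma$ and $g'(p_0)=\Lambda_\gamma^{-k}$, and $c_g=ab=a$ on this line by
\eqref{e:symbol}. Integrating in $t_1,\dots,t_n$ and summing over $g\neq1$ and $p_0$,
we obtain
$$
\sum_{\gamma\in\cG}\sum_{k\neq0}
\frac{\varphi(k\ell_\gamma)e^{ik\ell_\gamma/h}}{|1-\Lambda_\gamma^{-k}|}
\sum_{\tilde\gamma}\int_{\tilde\gamma}a\,dr+\cO(h^\beta\rho^C).
$$
The inner sum runs over the lifts of $\gamma$, and it equals $\ell_\gamma$ by
\eqref{e:partition}. The error is $\cO(h^{1/2})$.

It remains to consider $g=1$. If $t$ stays away from $0$, then $I_1=\cO(h^\infty)$. In
general the substitution $t=-hy_2$ gives
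$$
I_1=\frac{\psi_0(-t')}{2\pi h}\int_{\widetilde M}a\,dp\,dr\,d\eta+\cO(h^{\beta-1}\rho^C).
$$
The error is $\cO(h^{-\varepsilon})$. By Lemma~\ref{l:phase} and \eqref{e:partition}
the integral is $\vol(M)=2\pi\Area(\Sigma)$. Integration in $t_1,\dots,t_n$ produces
$\Area(\Sigma)R\varphi(0)$.
\end{proof}

This completes the proof of Theorem~\ref{t:trace}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Distribution of zeros}

The $s_j$ have bounded real parts and are symmetric about the real axis.

\begin{proof}[Proof of \eqref{e:weyl}]
Take $\varphi$ with $\varphi(0)=1$, and integrate \eqref{e:trace} over
$0\leq R\leq R_0$. By Fourier inversion, the $j$th term on the left gives
$$
2\pi\mathbf 1_{[-R_0,0]}(\Im s_j)
+\cO\big(\langle\Im s_j\rangle^{-\infty}+\langle\Im s_j+R_0\rangle^{-\infty}\big).
$$
By \eqref{e:local} the errors add up to $\cO(R_0)$. The right side gives
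$\frac12\Area(\Sigma)R_0^2+\cO(R_0^{1+\varepsilon})$.
\end{proof}

The next argument adapts Sj\"ostrand's theorem on damped waves \cite{Sj}; compare
\cite{FT24}.

\begin{proof}[Proof of \eqref{e:line}]
Fix $\varepsilon>0$ and $t\in\RR$ with $|t|$ large. The constants below do not depend
on $t$, and $h$ is small depending on $t$. By Pesin's formula, $\mathbf h$ is the
Liouville average of $\partial_t\log J_t|_{t=0}$. By the large deviation estimate
\cite{Kifer}, the set
$$
M_t:=\{J_t\geq e^{t\mathbf h+\varepsilon|t|}\}\subset M
$$
and its flow-out for unit time have volume at most $Ce^{-2\epsilon|t|}$, for some
$\epsilon>0$. Consider the projection to the $(p,\eta)$ variables of the part of
$\supp a\cap\widetilde M$ lying over $M_t$. It is compact and its area obeys the same
bound. Choose a cutoff $q(p,\eta)\in[0,1]$ equal to $1$ on this projection, whose
support has area at most $Ce^{-2\epsilon|t|}$.

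Fix a nonzero $\psi\geq0$ with small support. The operator $q(p,hD_p)$ on $L^2(S^1)$
is within $o(1)$ of an operator of rank at most $Ce^{-2\epsilon|t|}/h$. Up to
$C_Nk^{-N}$, the range of $B\Psi_\psi$ involves only $Ck$ Fourier modes in $r$. Take
$k=e^{\epsilon|t|}$. We obtain a subspace of $\cK$ of codimension
$n_0\leq Ce^{-\epsilon|t|}/h$ on which
$$
\|q(p,hD_p)B\Psi_\psi u\|_{L^2}\leq C_Ne^{-N\epsilon|t|}\|u\|_h .
$$
Let $u$ run through unit vectors of these subspaces as $h\to0$, and apply
Lemma~\ref{l:defect} to $\Psi_\psi u$. The resulting measure satisfies $\mu(M)\leq C$
and $\mu(M_t)\leq C_Ne^{-2N\epsilon|t|}$. For $N$ large, \eqref{e:B} (with a
translate of $\psi$) and \eqref{e:m} give
$$
\limsup\|V_t\Psi_\psi u\|_h^2\leq C\int_{\widetilde M}|b\circ e^{tX}|^2m\,d\mu
\leq C\int_MJ_t\,d\mu\leq Ce^{t\mathbf h+\varepsilon|t|}.
$$
So all but $n_0$ singular values of $V_t\Psi_\psi$ on $\cK$ are at most
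$Ce^{(t\mathbf h+\varepsilon|t|)/2}$. The others are at most $Ce^{C|t|}$.

Suppose that $n_1$ zeros satisfy $|\Im s_j+R|\leq1$ and
$t(\Re s_j-\mathbf h/2)>\varepsilon|t|$. Each gives an eigenvalue of $V_t\Psi_\psi$ of
modulus at least $C^{-1}e^{t\mathbf h/2+\varepsilon|t|}$. Weyl's product inequality
yields
$$
(C^{-1}e^{\varepsilon|t|/2})^{n_1}\leq e^{C|t|n_0}.
$$
Thus $n_1\leq C_\varepsilon e^{-\epsilon|t|}R$. Letting $R\to\infty$ and then
$t\to\pm\infty$ proves \eqref{e:line}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Inverse results}

\begin{proof}[Proof of Theorem~\ref{t:inverse}]
Two surfaces with the same length spectrum have the same function $\zeta_R$. Choose
$\sigma$ admissible for both. They then have the same $s_j$. By \eqref{e:weyl} their
areas agree, and by \eqref{e:weyl} and \eqref{e:line} so do their entropies.

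Fix $t>0$. Take $\varphi$ with $\varphi(t)=1$, supported so close to $t$ that its
support contains neither $0$ nor any other period of either flow. Subtracting the
two formulas \eqref{e:trace}, we see that the two values of \eqref{e:weights} differ
by $\cO(R^{-\delta})$ for all large $R$. So they are equal. These numbers are the
coefficients of $e^{-st}$ in $Z'(s)/Z(s)$, so they determine $Z$.

If the length spectrum is simple, take $t=\ell_\gamma$. The two orientations of
$\gamma$ have the same multiplier and contribute $2\ell_\gamma/(1-\Lambda_\gamma^{-1})$
to \eqref{e:weights}. All other terms come from shorter primitive geodesics. Hence
$\Lambda_\gamma$ is found by induction on the length.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:one}]
If $\sum|d(\ell)|e^{-\sigma\ell}<\infty$, then the quotient
$\prod_\ell(1-e^{-s\ell})^{d(\ell)}$ of the two Ruelle zeta functions is holomorphic
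and nonzero in $\Re s>\sigma$. So it suffices to prove the first statement. Finitely
many zeros do not affect \eqref{e:trace}. As in the previous proof, the two surfaces
therefore have the same sums \eqref{e:weights} and the same function $Z$.

On each surface,
\begin{equation}\label{e:volume}
\sum_{t\leq k\ell_\gamma\leq t+1}\ell_\gamma\Lambda_\gamma^{-k}\leq C,\qquad t>0 .
\end{equation}
Indeed, by expansivity, well spaced points on closed orbits with periods close to $t$
have disjoint Bowen balls of order $t$ and of a fixed small radius. By the volume
lemma \cite{BR}, these balls have volume at least $C^{-1}\Lambda_\gamma^{-k}$.

Since $(1-\Lambda^{-k})^{-1}=1+\cO(\Lambda^{-k})$, it follows that
$f(t):=\sum_{k\geq1}d(t/k)\,t/k$ is bounded. M\"obius inversion gives
$t|d(t)|\leq\sum_{k\geq1}|f(t/k)|$. For any $L$, at most $t/L$ terms of this sum have
$t/k\geq L$, and at most $C_L$ of the others are nonzero. Hence $d(t)\to0$ as
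$t\to\infty$. As $d$ takes integer values, it has finite support.

Suppose that $d\neq0$, and let $\ell_*$ be the largest point of its support. Then the
quotient of the Ruelle zeta functions has a zero or a pole at $2\pi i/\ell_*$. On the
other hand, the entire function $\zeta_0$ from the proof of Lemma~\ref{l:resonances}
is
$$
\zeta_0(s)=\exp\Big(-\sum_{\gamma\in\cG}\sum_{k\geq1}
\frac{e^{-sk\ell_\gamma}}{k(\Lambda_\gamma^k-1)(1-\Lambda_\gamma^{-k})}\Big),\qquad\Re s\gg1 .
$$
The function $Z/\zeta_R$ is given by the same expression without the factor
$1-\Lambda_\gamma^{-k}$. By \eqref{e:J} and \eqref{e:volume}, the two differ by a
factor which is holomorphic and nonzero in $\Re s>-\nu$. There are no resonances on
functions in $i\RR\setminus0$, see \cite[\S3.2]{DZ17}, so $\zeta_0$ has no zeros
there. Thus $Z/\zeta_R$ is holomorphic and nonzero at $2\pi i/\ell_*$ for both
surfaces. Since they have the same $Z$, this is a contradiction.
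\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
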